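\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\hull}{hull}

\begin{document}

\title{A diffusion on continuum trees that moves only at the leaves}
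\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the down-up dynamics on Cayley trees in which leaves are removed and new leaves are attached to existing vertices. Like Aldous's chain on cladograms, it has the Brownian continuum random tree as the scaling limit of its equilibrium. We show that its dynamics lies in a different universality class. The tree with $n$ vertices first changes macroscopically after order $n^{1+1/(2a)}=n^{2.2649\ldots}$ steps, rather than $n^2$, where $\Gamma(1-2a)=2\Gamma(1-a)^2$. The Poissonized chain converges, as a process with values in Gromov--Hausdorff--Prokhorov space, to a new reversible, self-similar, path-continuous Markov process with explicit correlation functions. De-Poissonizing the limit gives a reversible diffusion whose stationary law is that of the Brownian continuum random tree.
\end{abstract}

\maketitle

\section{Introduction}

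Our discrete trees are rooted, and a \emph{leaf} is a vertex without children. We begin with the critical case of a birth-and-death process on trees due to Fayolle, Krikun and Lasgouttes \cite{FKL}.

\begin{definition}\label{def:chain}
A \emph{trunk} of length $K\ge0$ is a path with vertices $0,\ldots,K$, rooted at $0$. The \emph{Poissonized leaf chain} is the Markov chain on finite trees containing the trunk in which each vertex acquires a new child at rate $1$, and each leaf outside the trunk is deleted at rate $e$. Its stationary version is denoted by $(X_t,\,t\in\R)$.
\end{definition}

In equilibrium, the trunk vertices are the roots of independent Galton--Watson trees with Poisson$(1)$ offspring. On large scales, therefore, $X_0$ is a Brownian tree. In this paper we determine how that tree moves.

The model closely resembles the Aldous chain \cite{Aldous00}, in which a new leaf is attached to the middle of an edge. Forman, Pal, Rizzolo and Winkel introduced their interval partition diffusions \cite{FPRW16} in order to construct the continuum limit of that chain, and they completed the construction in \cite{FPRW23}. Attaching leaves to vertices has a consequence that persists in the limit: the distance between two vertices cannot change while both exist. Branches can only grow and retreat at their tips. We will see that this produces another diffusion, running on another time scale.

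Let $a$ be the unique root in $(0,\frac12)$ of
\begin{equation}\label{eq:a}
 \Gamma(1-2a)=2\,\Gamma(1-a)^2,\qquad\text{and put}\quad z:=\frac1{2a}.
\end{equation}
Numerically, $a=0.39526\ldots$ and $z=1.2649\ldots$.

Let $\MM$ be the space of isometry classes of compact metric spaces with a finite measure and two marked points, under the Gromov--Hausdorff--Prokhorov (GHP) metric. We regard $X_t$ as a point of $\MM$, using graph distance, counting measure and the two ends of the trunk. For $Y\in\MM$, let $b\odot Y$ be $Y$ with distances multiplied by $b$ and masses by $b^2$. Let $\cT$ be Aldous's Brownian continuum random tree (CRT) \cite{AldousCRT}. The \emph{Brownian tree with trunk $r$}, denoted by $\cT_r$, is built from a Poisson process on $[0,r]\times(0,\infty)$ with intensity $(2\pi)^{-1/2}m^{-3/2}\,dx\,dm$: for each atom $(x,m)$, an independent copy of $\sqrt m\odot\cT$ is grafted onto the segment $[0,r]$ at $x$.

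\begin{theorem}\label{thm:main}
There is a constant $\kappa\in(0,\infty)$ for which the following holds with $t_N:=(\kappa N)^{1/a}$. If $N\to\infty$ and $K/N\to r\in(0,\infty)$, then
\[
 \big(N^{-1}\odot X_{t_Nt},\ t\in\R\big)\longrightarrow\big(\cX^r_t,\ t\in\R\big)
\]
in distribution, in the Skorokhod space of $\MM$-valued paths. The limit has these properties.
\begin{enumerate}
\item[(i)] It is a stationary, reversible Markov process with continuous paths, and $\cX^r_0\stackrel d=\cT_r$.
\item[(ii)] For $b>0$, the process $(b\odot\cX^r_{t/b^{1/a}},\,t\in\R)$ has the law of $\cX^{br}$.
\item[(iii)] For $t>0$, the law of $(\cX^r_0,\cX^r_t)$ is within $2rt^{-a}$ in total variation of the product of its marginals.
\end{enumerate}
\end{theorem}

Here ``Markov'' refers to the simple Markov property. This is also the sense in which the Aldous diffusion is a diffusion \cite{FPRW23}. By (ii), time scales like mass to the power $z$, whereas it scales like mass in the Poissonized processes of \cite{FPRW16,FPRW23}.

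The proof has two ingredients. The first is a description of the process by intervals. Each vertex lives during an interval of time, and these intervals grow as one walks towards the trunk. We show that they grow by absorbing the gaps of independent renewal sets. In the limit, each endpoint follows a stable subordinator of index $a$, and Proposition \ref{prop:corr} expresses all correlation functions of $\cX^r$ through such intervals. The second ingredient identifies the index.

\begin{theorem}\label{thm:life}
\begin{enumerate}
\item[(i)] The lifetime $\tau$ of a newborn vertex satisfies $\PP(\tau>t)\sim a\kappa\,t^{-1-a}$ as $t\to\infty$.
\item[(ii)] If the birth rate is lowered to $\lambda<1$, then the relaxation time of the chain is of order $(1-\lambda)^{-z}$ as $\lambda\uparrow1$, uniformly in $K$.
\end{enumerate}
\end{theorem}

A process on trees of unit mass is obtained by normalizing and changing time, in the spirit of the de-Poissonization of \cite{FPRW16}. Let $M_t$ be the total mass of $\cX^1_t$, and let $\rho$ be the inverse of $t\mapsto\int_0^tM_s^{-1/2}ds$.

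\begin{theorem}\label{thm:depois}
Bias the law of $\cX^1$ by $\sqrt{\pi/2}\,M_0^{-1/2}$. Then $\big(M_{\rho(u)}^{-1/2}\odot\cX^1_{\rho(u)},\,u\in\R\big)$ is a stationary, reversible Markov process with continuous paths. Its marginal law is that of the Brownian CRT, marked at the root and at a leaf sampled from its mass measure.
\end{theorem}

\subsection{A down-up chain on Cayley trees}

Consider the $n^{n-2}$ trees on $[n]=\{1,\ldots,n\}$, rooted at $n$. In one step of the \emph{leaf chain}, a vertex is chosen uniformly from $[n-1]$. If it is a leaf, it is detached and then joined to a uniformly chosen vertex among the other $n-1$. Otherwise nothing happens. The uniform distribution is reversible, and we start the chain from it.

Let $\Delta(m)$ be the greatest height of a subtree of the initial tree whose root has been detached during the first $m$ steps, with $\Delta(m)=0$ if there is none. This is the depth to which the initial tree has been eroded. The whole tree has height of order $\sqrt n$.

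\begin{theorem}\label{thm:fixed}
We have $\Delta(m_n)/\sqrt n\to0$ in probability if and only if $m_n=o(n^{1+z})$. Moreover, the relaxation time of the leaf chain is at least a constant times $n^{1+z}$.
\end{theorem}

The Aldous chain, by comparison, has relaxation time \cite{Schweinsberg} and mixing time \cite{FT} of order $n^2$. After that many steps, the leaf chain has eroded only a vanishing fraction of the height of its tree.

Theorem \ref{thm:fixed} locates the onset of macroscopic motion up to constant factors. We do not prove a matching upper bound on the relaxation time at fixed $n$, nor a limit theorem at fixed $n$. In particular, we do not claim that the process of Theorem \ref{thm:depois} is such a limit.

\begin{conjecture}
The leaf chain has relaxation time of order $n^{1+z}$, and on this time scale it converges to a diffusion on continuum trees of unit mass.
\end{conjecture}

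\subsection{Wider picture: universality of dynamics on the Brownian CRT}

The Brownian CRT is the limit of very many models of random trees, and one would like to know whether reversible down-up dynamics on these models also share a limit. The Aldous chain converges in a space of trees without metric \cite{LMW}, and in the sense of finite-dimensional distributions in GHP space \cite{FPRW23}. The authors of \cite{FPRW23} expect their result to be part of an invariance principle. Our theorems show that such a principle cannot include the simplest leaf-moving dynamics on Cayley trees, and they identify what takes its place in the Poissonized setting.

Other known dynamics preserving the Brownian CRT either regraft whole subtrees \cite{EPW,EW} or come from algorithms that only add, or only remove, vertices \cite{CCFT,CCS,CM}. Among the latter, Caraceni, Curien and Stephenson \cite{CCS} showed that the measure used to grow a uniform binary tree by its leaves is multifractal.

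There were earlier signs that moving leaves is anomalously slow. In polymer physics, chains of this type are called amoeba algorithms \cite{SK}, and they were expected to equilibrate in $n^2$ steps. Simulations by van der Hoek, Rosa and Everaers \cite{HRE}, for trees of degree at most three with up to a few hundred vertices, instead suggested an exponent near $2.4$. For a related reversible growth model on the binary tree, Puha \cite{Puha} used the Dirichlet and Thomson principles to place the critical exponent of the survival probability in $[\frac52,1+\frac{\sqrt{13}}2]$. We expect, but do not prove, that its value is $z+\frac32$.

The critical ratio of the rates and the renewal equation \eqref{eq:renewal} are due to \cite{FKL}. That equation has the form of a schematic mode-coupling equation from the theory of glasses. In that theory, relations like \eqref{eq:a} are obtained by inserting a power law \cite{Gotze}. Perrupato and Rizzo \cite{PR} predicted the same number $a$ for kinetically constrained spin models on trees. Here the power law is proved, by a maximum principle.

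Sections \ref{sec:space} and \ref{sec:ingr} collect preliminaries and prove Theorem \ref{thm:life}, with the analysis of the renewal equation deferred to Appendix \ref{app}. Theorems \ref{thm:main} and \ref{thm:depois} are proved in Sections \ref{sec:fdd} and \ref{sec:process}. Section \ref{sec:fixed}, which does not use those two sections, proves Theorem \ref{thm:fixed}.

\section{The state space $\MM$ and sampled subtrees}\label{sec:space}

The letters $c,C$ denote positive constants whose values may change. They may depend on $r$ and on parameters that have been fixed. We write $f\asymp f'$ if $cf\le f'\le Cf$, and $*$ for convolution on $[0,\infty)$.

The space $\MM$ is complete and separable \cite{ADH}. A \emph{polynomial} on $\MM$ is a function of the form
\[
 \Phi(Y)=\int f\big(D(y_1,\ldots,y_k)\big)\,\mu(dy_1)\cdots\mu(dy_k),
\]
where $\mu$ is the measure of $Y$, the function $f$ is bounded and continuous, and $D$ is the matrix of distances between the $y_i$ and the two marked points. Polynomials are continuous. By Gromov's reconstruction theorem (see \cite{GPW}), countably many polynomials with compactly supported $f$ separate the spaces whose measure has full support. Brownian trees are such spaces.

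For a finite tree $T$, we write $|T|$ for its number of vertices, $\hgt(T)$ for its height, and $T_v$ for the subtree consisting of $v$ and its descendants. The one-vertex tree is $\bullet$. Adding a child to $v$ gives the tree $T+v$, and we set $\nabla_vf(T):=f(T+v)-f(T)$.

The Poisson$(1)$ Galton--Watson law on isomorphism classes is $\nu(T)=e^{-|T|}/|\Aut T|$. Under $\nu$, the subtrees of the children of the root form a Poisson process with intensity $\nu$. Hence, in any given generation, the mean number of vertices with subtree $T$ is $\nu(T)$. We use the classical estimates
\begin{equation}\label{eq:GW}
 \nu(|T|=n)\sim(2\pi)^{-1/2}n^{-3/2},\qquad\nu(\hgt\ge h)\sim2/h,\qquad\nu(\hgt=h)\le Ch^{-2}.
\end{equation}
Given $|T|=n$, the tree is the shape of a uniform Cayley tree, $n^{-1/2}\odot T$ converges to $\cT$ \cite{AldousCRT,LeGall}, and all moments of $\hgt(T)/\sqrt n$ are bounded \cite{ADJ}. It follows that
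\begin{equation}\label{eq:marginal}
 N^{-1}\odot X_0\longrightarrow\cT_r\quad\text{in distribution in $\MM$, when }K/N\to r.
\end{equation}
Indeed, the trees on the trunk with more than $\varepsilon N^2$ vertices converge to the corresponding Poisson process. The remaining trees have mean total size at most $C\sqrt\varepsilon N^2$, and the probability that one of them is higher than $hN$ is at most $C\varepsilon^{3/2}h^{-4}$.

\begin{definition}
A \emph{$k$-configuration} is a finite tree containing the trunk, with vertices $x_1,\ldots,x_k$, not necessarily distinct, that span it together with the trunk. Isomorphic configurations are identified.
\end{definition}

A \emph{shape} is a planted binary tree with $k+1$ labeled leaves, standing for $x_1,\ldots,x_k$ and the far end of the trunk. There are $(2k-1)!!$ shapes, each with $2k+1$ edges. Every configuration is obtained by giving the edges of some shape non-negative integer lengths that sum to $K$ along the trunk. Thus $2k$ lengths are free. The representation is unique when all lengths are positive, and otherwise we call the configuration \emph{degenerate}. For fixed $k$ and $H$, only $O(N^{2k-1})$ degenerate configurations lie within distance $HN$ of the trunk.

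\section{Ingredients: families, renewal sets and lifetimes}\label{sec:ingr}

\subsection{Families and the renewal equation}

In this section we allow a birth rate $\lambda\in[\frac12,1]$, and we drop it from the notation when $\lambda=1$. Let $\PP^\lambda_T$ be the law of the dynamics started from $T$ with no trunk, so that the root, too, is deleted at rate $e$ while it is a leaf. Let $\tau$ be the time at which this happens. Put
\[
 G_\lambda(t):=\PP^\lambda_\bullet(\tau>t),\qquad g_\lambda(t):=\lambda\int_t^\infty G_\lambda(s)ds,\qquad u_t(T):=\PP_T(\tau>t).
\]
Using common birth and deletion clocks shows that $\tau$ increases with $T$ and with $\lambda$.

Define $\eta$ by $1-\eta=\sum_T\lambda^{|T|}\nu(T)$. Then $1-\eta=\lambda e^{-\eta}$, so $\eta\asymp\sqrt{1-\lambda}$. The Galton--Watson law with Poisson$(1-\eta)$ offspring is $\nu_\lambda(T):=\lambda^{|T|}\nu(T)/(1-\eta)$.

This law is reversible when the root is immortal. To see this, give the other vertices independent uniform labels in $[0,1]$. Relative to Lebesgue measure on label sets and counting measure on the trees with given labels, $\nu_\lambda$ has density proportional to $(\lambda/e)^{|T|}$, which is detailed balance. Note that this argument keeps track of the identities of the vertices.

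\begin{lemma}[cf.\ \cite{FKL}]\label{lem:renewal}
Under $\PP_\bullet^\lambda$, the mean time spent in state $T$ is $\lambda^{|T|-1}\nu(T)$. Consequently $g_\lambda(t)=\sum_T\lambda^{|T|}\nu(T)\PP_T^\lambda(\tau>t)$ and $g_\lambda(0)=1-\eta$. Moreover,
\begin{equation}\label{eq:renewal}
 G_\lambda+G_\lambda*e^{\eta+g_\lambda}=1.
\end{equation}
\end{lemma}

\begin{proof}
Start from a single immortal root. This chain is irreducible and non-explosive, so it converges in law to $\nu_\lambda$. At time $t$, the subtrees of the root's children form a Poisson process, whose intensity is $\lambda$ times the mean occupation measure of $\PP_\bullet^\lambda$ on $[0,t]$. Under $\nu_\lambda$ their intensity is $\lambda^{|T|}\nu(T)$. This proves the first claim, and the Markov property gives the formula for $g_\lambda$.

Give the root a Poisson clock of rate $e$, and let $R$ be the set of rings at which it has no children. Then $R$ is a renewal set with gaps distributed as $\tau$. Its renewal density at $s$ is $e\exp(-\lambda\int_0^sG_\lambda)=e^{\eta+g_\lambda(s)}$. Decomposing according to the last renewal before $t$ gives \eqref{eq:renewal}.
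\end{proof}

For $\lambda=1$ we obtain $\EE_\bullet\tau=1$ and $G+G*e^g=1$. Proposition \ref{prop:power} deduces from this that
\begin{equation}\label{eq:tails}
 g(t)\sim\kappa t^{-a},\qquad G(t)\sim a\kappa t^{-1-a}
\end{equation}
for some $\kappa\in(0,\infty)$. This defines $\kappa$ and proves Theorem \ref{thm:life}(i). We will use that $\frac13<a<\frac12$.

The semigroup of $(\PP_T)$, killed at $\tau$, is self-adjoint on $L^2(\nu)$. With $f(\emptyset)=0$ and $Uf(T):=\sum_{v\in T}\nabla_vf(T)$, its generator and Dirichlet form are
\[
 Lf(T)=Uf(T)+e\sum_{\text{leaves }v}\big(f(T-v)-f(T)\big),\qquad
 \cE(f)=f(\bullet)^2+\sum_T\nu(T)\sum_{v\in T}\big(\nabla_vf(T)\big)^2.
\]
Since $u_t$ is the image of the constant $1$ under the semigroup,
\begin{equation}\label{eq:spectral}
 \langle u_s,u_t\rangle_\nu=g(s+t),\qquad\cE(u_t)=G(2t).
\end{equation}
By the spectral theorem, $g$ and $G$ are completely monotone.

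A \emph{family} is the full history of a vertex and its descendants. Let $\QQ$ be the $\sigma$-finite measure on families under which the birth time of the root is distributed according to Lebesgue measure on $\R$ and the subsequent evolution has law $\PP_\bullet$. By Lemma \ref{lem:renewal}, we can construct $(X_t)$ by attaching to each trunk vertex an independent Poisson process of families with intensity $\QQ$. All the $X_t$ are then subtrees of one tree $\XX$, made of the vertices that ever live.

\subsection{Erosion of the initial tree}

Under $\PP_T$, each initial vertex $v$ has a renewal set $R_v$ as in the proof of Lemma \ref{lem:renewal}, built from its clock and from the children born to it after time $0$. These sets are independent. The vertex $v$ dies at the first point of $R_v$ after all its initial children have died. Conditioning on the last point before $t$ of the root's renewal set, we find
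\begin{equation}\label{eq:recursion}
 1-u_t(T)=\int_0^tG(t-s)e^{g(s)}\prod_{v\text{ child of the root}}\big(1-u_s(T_v)\big)\,ds.
\end{equation}

\begin{lemma}\label{lem:erosion}
For all $T$ and $t\ge0$, we have $\PP_T(\tau\le t)\le2\exp\big(-c\hgt(T)/(1+t)^a\big)$.
\end{lemma}

\begin{proof}
Let $v_0,\ldots,v_h$ be a longest path from the root. Put $s_0=t$, and let $s_{i+1}$ be the last point of $R_{v_i}\cup\{0\}$ in $[0,s_i]$. If $\tau\le t$, then by induction each $v_i$ dies by time $s_{i+1}$, so $s_{h+1}>0$.

The sequence $(s_i)$ is a non-increasing Markov chain. From $s$ it enters $[0,s/2]$ in one step with probability
\[
 G(s)+\int_0^{s/2}e^{g(x)}G(s-x)dx\ge(1+s/2)G(s)\ge c(1+s)^{-a},
\]
and from $s\le1$ it jumps to $0$ with probability at least $G(1)$. Summing over dyadic scales, the mean hitting time of $0$ from any point of $[0,t]$ is at most $C(1+t)^a$. Markov's inequality and the Markov property now give the exponential bound.
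\end{proof}

\subsection{Relaxation below criticality}

\begin{proposition}\label{prop:gap}
Replace the trunk by any finite tree of immortal vertices, and let $\lambda<1$. The spectral gap of the resulting chain is at least $c(1-\lambda)^z$, where $c$ is an absolute constant.
\end{proposition}

\begin{proof}
Multiplying \eqref{eq:renewal} by $1-\eta=\lambda e^{-\eta}$ and subtracting $\lambda G_\lambda*1=1-\eta-g_\lambda$ gives
\begin{equation}\label{eq:sub}
 g_\lambda=e^{-\eta}\lambda G_\lambda+\lambda G_\lambda*(e^{g_\lambda}-1).
\end{equation}
By \eqref{eq:tails}, we can choose $S\asymp\eta^{-1/a}$ with $g(S)\le\eta/2$. Since $a<\frac12$, we have $1+\int_0^Sg^2\le C\eta^2S$. For $0<\gamma\le1/S$, put $I=I(s):=\int_0^se^{\gamma t}g_\lambda(t)dt$. Integration by parts, and the bound $g_\lambda\le g$, yield
\[
 \int_0^se^{\gamma t}\lambda G_\lambda(t)dt\le1-\eta+\gamma I,\qquad\int_0^se^{\gamma t}g_\lambda(t)^2dt\le e\int_0^Sg^2+\frac\eta2I.
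\]
As $e^x-1\le x+x^2$ on $[0,1]$, it follows from \eqref{eq:sub} that, for an absolute constant $C_1\ge1$,
\[
 I\le(1-\eta+\gamma I)\big((1+\eta/2)I+C_1\eta^2S\big).
\]
Take $\gamma=1/(32C_1S)$. If $\gamma I\le\eta/4$, this inequality gives $I\le4C_1\eta S$, that is, $\gamma I\le\eta/8$. Since $I$ is continuous and $I(0)=0$, it stays bounded. Therefore $g_\lambda(t)=O(e^{-\gamma t})$.

Two stationary copies of the chain with independent initial states, in which the immortal vertices give birth to the same families, agree once all initial mortal vertices have died. Hence the autocovariance of every bounded function is $O(e^{-\gamma t})$. By the spectral theorem, the gap is at least $\gamma\asymp(1-\lambda)^z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:life}(ii)]
Only the lower bound on the relaxation time remains. Let $h=(1-\lambda)^{-1/2}$ be large. By Lemma \ref{lem:erosion}, there is $t\asymp h^{1/a}$ such that $u_t\ge\frac12$ on $\{\hgt\ge h\}$. Let $F$ be the sum of $u_t$ over the subtrees of the mortal children of vertex $0$. Its Dirichlet form is at most $\cE(u_t)\le C/(ht)$. Its variance is $\sum_T\lambda^{|T|}\nu(T)u_t(T)^2$. This is at least $c/h$, because \eqref{eq:GW} gives $\nu(\hgt\ge h,\,|T|\le Ch^2)\ge1/h$ for large $C$.
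\end{proof}

\section{Growing intervals and finite-dimensional distributions}\label{sec:fdd}

From now on $\lambda=1$, unless stated otherwise.

\subsection{Intervals that absorb renewal gaps}

Let $R$ be a stationary renewal set in $\R$ with gaps distributed as $\tau$. Since $\EE_\bullet\tau=1$, it misses a given interval of length $\ell$ with probability $g(\ell)$. For a compact interval $I$, let $R[I]$ be the smallest interval containing $I$ with both endpoints in $R$. Given independent copies $R_k$, $k\ge1$, the \emph{interval chain} is defined by $I_k=R_k[I_{k-1}]$. Each of its endpoints is a random walk whose steps have tail $g$.

For the continuum version, take a Poisson process of pairs $(x,(b,b+\ell))$, with $x>0$, of intensity
\[
 dx\,db\;a(1+a)\ell^{-2-a}d\ell.
\]
Fix $\delta>0$ and start from a compact interval $I(0)$. As $x$ increases, absorb each interval of length $\ell>\delta$ that meets the current one, and call the closure of the result $I^\delta(x)$. Each endpoint of $I^\delta$ is a compound Poisson process. As $\delta\downarrow0$, the intervals $I^\delta(x)$ increase, and the tail of the L\'evy measure increases to $y\mapsto y^{-a}$. Hence $I(x):=\overline{\bigcup_\delta I^\delta(x)}$ is compact, and each endpoint moves as a stable subordinator with that L\'evy measure. We say that $I(x)$ is $I(0)$ \emph{grown for length $x$}.

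\begin{lemma}\label{lem:grow}
If $I_0/t_N\to I(0)$ and $k/N\to x>0$, then $I_k/t_N\to I(x)$ in distribution.
\end{lemma}

\begin{proof}
Let $I_k^\delta\subseteq I_k$ be the chain that absorbs only gaps longer than $\delta t_N$. Fix $A>0$, and consider the gaps of this kind that meet $[-At_N,At_N]$. Gaps $(b,b+\ell)$ of $R$ have intensity $db\,\PP_\bullet(\tau\in d\ell)$, and by \eqref{eq:tails},
\[
 Nt_NG(t_N\ell)\to a\ell^{-1-a},\qquad Ng(t_N\ell)\to\ell^{-a}.
\]
Thus $N$ times the intensity of the rescaled gaps under consideration converges weakly to its continuum counterpart. The renewal density is at most $e$, so a single $R_j$ has two such gaps with probability $O(N^{-2})$. Hence these gaps, indexed by $j/N$, converge to the Poisson process. As long as it stays in $[-A,A]$, the interval $I^\delta(x)$ is an almost surely continuous function of $I(0)$ and of finitely many atoms. Letting $A\to\infty$, we get $I^\delta_k/t_N\to I^\delta(x)$ in distribution.

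Let $Y_N^\delta\le Y_N$ be the right endpoints of $I_k^\delta/t_N$ and $I_k/t_N$. By the stable limit theorem, $Y_N$ converges in law to the right endpoint of $I(x)$. Therefore
\[
 \lim_{\delta\downarrow0}\lim_{N\to\infty}\EE\big[\arctan Y_N-\arctan Y_N^\delta\big]=0.
\]
By tightness, $Y_N-Y_N^\delta\to0$ in probability in the same iterated limit. The left endpoints are treated in the same way, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:coalesce}
There is $\beta\in(0,1)$ such that the interval chains $(I_k)$ and $(I_k')$ started from $\{0\}$ and $\{t\}$, $t\ge0$, and driven by the same renewal sets, satisfy
\[
 \PP(I_k\ne I'_k)\le C\big((1+t)^a/(1+k)\big)^\beta.
\]
\end{lemma}

\begin{proof}
The chain $(J_k)$ started from $[0,t]$ contains both. If $R_k$ misses $J_{k-1}$, then all three agree from step $k$ on. Let $\sigma$ be the first such $k$.

Given $|J_{k-1}|=\ell$, this event has probability $g(\ell)\ge c(1+\ell)^{-a}$. Also $|J_k|=\ell+Y+Y'$, where $Y$ and $Y'$ each have tail $g$. For $0<b\le a/2$, subadditivity of $y\mapsto(1+y)^b-1$ gives
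\[
 \EE\Big(1+\frac{Y+Y'}{1+\ell}\Big)^b-1\le2b\int_0^\infty(1+y)^{b-1}g\big((1+\ell)y\big)dy\le Cb(1+\ell)^{-a}.
\]
Hence, for a small fixed $b$, the process $(1+|J_k|)^b\one\{\sigma>k\}$ is a supermartingale. For any $x>0$, it follows that
\[
 \PP(\sigma>k)\le\big((1+t)/x\big)^b+\PP(|J_k|\le x)\le\big((1+t)/x\big)^b+e^{-kg(x)}.
\]
We may assume that $q:=k/(1+t)^a\ge1$. The choice $x=(1+t)q^{1/(2a)}$ gives the bound $q^{-b/(2a)}+e^{-c\sqrt q}$.
\end{proof}

\subsection{Correlation functions}

Fix a $k$-configuration and times $s_1,\ldots,s_k$. Give each vertex $v$ outside the trunk an independent copy $R_v$ of the stationary set $R$. Working from the leaves towards the trunk, define
\[
 E_v:=\{s_i\colon x_i=v\}\cup\bigcup_{w\text{ child of }v}I_w,\qquad I_v:=R_v[\hull(E_v)],
\]
where $\hull$ is the convex hull. Call $v$ \emph{admissible} if $R_v\cap\hull(E_v)\subseteq E_v$. This is automatic when $E_v$ is an interval.

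\begin{proposition}\label{prop:many}
The mean number of tuples $(y_1,\ldots,y_k)\in X_{s_1}\times\cdots\times X_{s_k}$ that span the given configuration in $\XX$ equals the probability that all its vertices outside the trunk are admissible.
\end{proposition}

\begin{proof}
Let $\Xi$ be a Poisson process of families with intensity $\QQ$, and take an independent Poisson clock of rate $e$ on $\R$. Let $R$ be the set of rings at which no family of $\Xi$ is alive. At a given time, no family is alive with probability $e^{-1}$, and this event involves only earlier births. By the Mecke formula for the clock, $R$ has intensity $1$, and the evolution from one point of $R$ to the next is that of the family of a newborn vertex. So $R$ is the stationary renewal set above. Moreover, if each gap of $R$ is combined with the atoms of $\Xi$ born in it to form a family, then these families have intensity $\QQ$.

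Now let $v$ be a vertex of the configuration outside the trunk. For a family, count the embeddings of the subtree at $v$ that send $v$ to the root and each $x_i$ to a vertex alive at time $s_i$. We claim that, for $f\ge0$, the $\QQ$-integral of this count, multiplied by $f$ of the life interval of the root, equals
\[
 \EE\big[f(I_v);\ v\text{ and its descendants are admissible}\big].
\]
Assume the claim for the children $w$ of $v$, of which there may be none. An embedding assigns distinct atoms of $\Xi$ to these children. By the multivariate Mecke formula \cite{LP}, summing over such atoms amounts to adding independent $\QQ$-distributed families to $\Xi$. If their life intervals are the $I_w$, adding them deletes from $R$ the points of $\bigcup_wI_w$. The added families and the times $s_i$ with $x_i=v$ then lie in a single gap exactly when $R\cap\hull(E_v)\subseteq E_v$, and that gap is $R[\hull(E_v)]$. This proves the claim by induction. One more use of the Mecke formula, at the trunk vertices, completes the proof.
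\end{proof}

Consider a shape with positive real edge lengths, and times $s_1,\ldots,s_k$. Place the interval $\{s_i\}$ at leaf $i$. Grow the intervals independently along the edges towards the trunk, and at each branch point off the trunk continue with the hull of the two incoming intervals. Let $W_{s_1,\ldots,s_k}$ be the probability that the two incoming intervals intersect at every such branch point.

Let $\mu_t$ be $N^{-2}$ times the counting measure on $X_{t_Nt}$. Until the end of Section \ref{sec:process}, distances in $\XX$ are divided by $N$, and $K/N\to r$.

\begin{proposition}\label{prop:corr}
For continuous $f$ with compact support,
\[
 \EE\int f\big(D(y_1,\ldots,y_k)\big)\,\mu_{s_1}(dy_1)\cdots\mu_{s_k}(dy_k)\longrightarrow\sum_{\text{\rm shapes}}\int f(D)\,W_{s_1,\ldots,s_k},
\]
where the last integral is with respect to Lebesgue measure on the $2k$ free edge lengths, the trunk having length $r$.
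\end{proposition}

\begin{proof}
By Proposition \ref{prop:many}, the left side is a Riemann sum with weights in $[0,1]$, to which degenerate configurations contribute $O(1/N)$. It suffices to show that the weight tends to $W_{s_1,\ldots,s_k}$ when the rescaled lengths have positive limits.

Applying Lemma \ref{lem:grow} edge by edge gives joint convergence of the rescaled intervals arriving at the branch points. The two intervals arriving at a branch point are independent, and their limiting endpoints have no atoms. So, in the limit, they either overlap in their interiors or lie a positive distance apart. In the first case the branch vertex is admissible for large $N$. In the second case it is admissible with probability tending to zero, because $g(\varepsilon t_N)\to0$ for each $\varepsilon>0$. All other vertices are admissible.
\end{proof}

The passage from moments to laws follows a standard method for random genealogies; compare \cite{FRS}.

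\begin{corollary}\label{cor:fdd}
The finite-dimensional distributions of $(N^{-1}\odot X_{t_Nt})$ converge, to a limit that depends only on $r$.
\end{corollary}

\begin{proof}
By \eqref{eq:marginal} they are tight, and in every limit point all the measures have full support. So it is enough to identify the limit law of a vector $(\Phi_1,\ldots,\Phi_l)$, where $\Phi_i$ is a polynomial with compactly supported kernel, evaluated at a time $s_i$.

Choose a continuous, compactly supported function $\chi\ge0$ of the distance to the root such that $M:=\sum_i\mu_{s_i}(\chi)$ satisfies $|\Phi_i|\le CM^{k_i}$, where $k_i$ is the degree of $\Phi_i$. By Proposition \ref{prop:corr}, all mixed moments of $(\Phi_1,\ldots,\Phi_l,M)$ converge, and the limit of $\EE M^k$ is at most $C^kk!$. Hence, for any real polynomial $P$ and any limit point, the function $s\mapsto\EE[P(\Phi_1,\ldots,\Phi_l,M)e^{-sM}]$ is analytic in a half-plane $\operatorname{Re}s>-c$ and is determined by these moments. By the Stone--Weierstrass theorem, its values for $s>0$ and all $P$ determine the law.
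\end{proof}

\section{The limit as a path-continuous Markov process}\label{sec:process}

\subsection{Tightness and path-continuity}

For $H\ge1$, let $Y_t$ be the set of vertices of $X_{t_Nt}$ within rescaled distance $H$ of the trunk, and let $\mu_t^H$ be the restriction of $\mu_t$ to $Y_t$. We compare these sets by the Hausdorff distance $d_{\rm Haus}$ in $\XX$. For a finitely supported signed measure $\sigma$ on $\XX$, we use the norm given by
\[
 \|\sigma\|^2:=\sigma(\XX)^2+\frac1N\sum_{v\ne0}\sigma(\XX_v)^2=\iint\big(1+|x\wedge y|\big)\,\sigma(dx)\sigma(dy),
\]
where $|x\wedge y|$ is the rescaled distance from $0$ to the last common ancestor of $x$ and $y$.

\begin{lemma}\label{lem:moments}
Let $s,t\in[0,1]$ and $\delta:=|t-s|+1/t_N$. For integers $p\ge3$,
\[
 \EE\,d_{\rm Haus}(Y_s,Y_t)^p\le C_pH\delta^{a(p-2)},\qquad\EE\|\mu^H_t-\mu^H_s\|^{2p}\le C_{p,H}\,\delta^{2a\beta p}.
\]
\end{lemma}

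\begin{proof}
Let $s<t$, and note that $(1+t_N(t-s))^a=\kappa N\delta^a$. Suppose that some vertex of $Y_s$ is more than $2n$ edges away from $Y_t$. Then it has an ancestor whose graph distance to the trunk is a positive multiple of $n$, whose subtree has height at least $n$ at time $t_Ns$, and which is dead at time $t_Nt$. By Lemma \ref{lem:erosion}, the mean number of such vertices is at most
\[
 (K+1)\,\frac{HN}n\,\nu(\hgt\ge n)\cdot2e^{-cn/(N\delta^a)}.
\]
By reversibility, the same bound applies with $Y_s$ and $Y_t$ exchanged. Thus
\[
 \PP\big(d_{\rm Haus}(Y_s,Y_t)>h\big)\le CHh^{-2}e^{-ch/\delta^a}\qquad\text{for }h\ge4/N.
\]
Since $1/N\le C\delta^a$, integrating gives the first estimate.

For the second, put $k=2p$. The quantity $\|\mu_t^H-\mu_s^H\|^{k}$ is the integral against $(\mu_t-\mu_s)^{\otimes k}$ of a bounded function of the configuration, which vanishes unless the configuration lies within distance $H$ of the trunk. By Proposition \ref{prop:many}, each configuration receives the weight
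\[
 N^{-2k}\,\EE\sum_{s_1,\ldots,s_k\in\{t_Ns,\,t_Nt\}}(-1)^{\#\{i\colon s_i=t_Ns\}}\,\one\{\text{all vertices are admissible}\},
\]
where we use the same sets $R_v$ in all $2^k$ terms.

Let $n_i$ be the length of the edge of the shape that ends at $x_i$. If the intervals started from $t_Ns$ and $t_Nt$ agree after the $n_i$ steps along this edge, then the indicator does not depend on $s_i$, and the sum vanishes. These events are independent for different $i$. By Lemma \ref{lem:coalesce}, the weight is at most
\[
 C_pN^{-2k}\prod_{i=1}^k\big(N\delta^a/(1+n_i)\big)^\beta
\]
in absolute value. We sum over the shapes and the $2k$ free lengths, using $\beta<1$.
\end{proof}

\begin{proposition}\label{prop:tight}
The processes $(N^{-1}\odot X_{t_Nt})$ are tight in Skorokhod space, and all limit points have continuous paths.
\end{proposition}

\begin{proof}
By stationarity, \eqref{eq:marginal} and \cite[Theorems 3.7.2 and 3.10.2]{EK}, it suffices to show that the GHP modulus of continuity on $[0,1]$ tends to zero in probability when first $N\to\infty$ and then the mesh tends to zero. We call a modulus with this property \emph{negligible}.

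Take a dyadic grid in $[0,1]$ with spacing of order $N^{-12}$. The set $Y_t$ jumps at rate at most $(1+e)t_N|Y_t|$, and $\EE|Y_t|^2\le C_HN^4$. So the probability that some grid interval contains two jumps is at most $C_Ht_N^2N^{-8}$, which tends to zero because $a>\frac13$. For distinct grid points we have $\delta\le C|t-s|^{1/6}$, because $a<\frac12$. Kolmogorov's chaining argument uses only the triangle inequality, so it applies on the grid, with Lemma \ref{lem:moments} for large $p$. It shows that the moduli of $(Y_t)$ in $d_{\rm Haus}$ and of $(\mu_t^H)$ in $\|\cdot\|$ are negligible.

Chaining also gives $\EE\max_td_{\rm Haus}(Y_0,Y_t)^p\le C_pH$, where the maximum is over the grid. Hence this maximum exceeds $H/3$ with probability $O(H^{1-p})$. The rescaled height of $X_0$ is tight. Consequently, for large $H$ and $N$, with probability close to one we have $Y_t=X_{t_Nt}$ for all $t\in[0,1]$. We work on this event.

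It remains to pass from $\|\cdot\|$ to the Prokhorov distance. Fix $h>0$. By the Hausdorff modulus and \eqref{eq:marginal}, the set $\bigcup_{t\in[0,1]}Y_t$ is covered by balls of radius $h$ around a tight number $J$ of its points. These points and the root span a subtree $Y^*$ of rescaled length at most $J(H+K/N)$. Let $f$ be $1$-Lipschitz with $|f|\le1$, and let $f^*$ be $f$ composed with the projection onto $Y^*$. Then $|f-f^*|\le h$ on each $Y_t$. For $\sigma=\mu_t-\mu_s$,
\[
 \sigma(f^*)=f(0)\sigma(\XX)+\sum_{v\in Y^*\setminus\{0\}}\big(f(v)-f(\text{parent of }v)\big)\sigma(\XX_v).
\]
By the Cauchy--Schwarz inequality,
\[
 |\sigma(f)|\le h\big(\mu_s(\XX)+\mu_t(\XX)\big)+\Big(1+\sqrt{J(H+K/N)}\Big)\|\sigma\|.
\]
The supremum of the total masses is tight, and $h$ is arbitrary. So the modulus of $(\mu_t)$ is negligible in the bounded Lipschitz metric, and hence in the Prokhorov metric.
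\end{proof}

Together with Corollary \ref{cor:fdd}, this proves the convergence in Theorem \ref{thm:main}. Stationarity and reversibility pass to the limit. Replacing $N$ by $N/b$ gives (ii).

For (iii), divide the families on the trunk into three independent classes: those alive at time $0$ but not at $t_Nt$, those alive at $t_Nt$ but not at $0$, and those alive at both times. The last class has mean size $(K+1)g(t_Nt)\to rt^{-a}$. If we use an independent copy of it to build the second tree, the two trees become independent. This changes nothing when the class and its copy are both empty. Since total variation distance is lower semicontinuous, (iii) follows.

\subsection{The Markov property}

The difficulty is that the future might depend on features of $X_0$ that disappear in the limit. We exclude dependence on small subtrees by Proposition \ref{prop:gap}, and dependence on the exact lengths of long branches by monotonicity.

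\begin{proposition}
The process $\cX^r$ has the Markov property.
\end{proposition}

\begin{proof}
We first take $K$ uniform on the integers in $[N,2N]$. The limit $\cX$ is then the mixture of the $\cX^r$ over $r$ uniform in $[1,2]$.

Let $\Phi$ be a finite product of functions $\Psi/(1+\Psi)$, where each $\Psi$ is a polynomial whose kernel is non-negative and non-decreasing in every distance. Such functions are continuous, take values in $[0,1]$, and form a multiplicative class. Countably many of them separate the fully supported spaces, as one sees from the kernels $\prod_{i,j}(1-e^{-D_{ij}})^{n_{ij}}$. Fix $t>0$, and let
\[
 F_N(X_0):=\EE\big[\Phi(N^{-1}\odot X_{t_Nt})\,\big|\,X_0\big].
\]
By the spectral theorem, its Dirichlet form satisfies $\EE\sum_v(\nabla_vF_N(X_0))^2\le1/(t_Nt)$.

\emph{Step 1: reduction to a finite configuration.} Mark the vertices of $X_0$ outside the trunk independently with probability $p=\theta/N^2$. Number the marks in random order, and let $\cC$ be the configuration they span. Given $\cC$, the trees hanging from its vertices are independent with law $\nu_\lambda$, where $\lambda=1-p$. Proposition \ref{prop:gap}, with $\cC$ as the immortal tree, gives
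\begin{equation}\label{eq:core}
 \EE\Var(F_N\mid\cC)\le Cp^{-z}\,\EE\sum_v(\nabla_vF_N)^2\le C\theta^{-z}/t.
\end{equation}
Write $f_N(\cC):=\EE[F_N\mid\cC]$. The description of the conditional law defines $f_N$ on all configurations, with any trunk length.

\emph{Step 2: $f_N$ is non-decreasing in each edge length of a non-degenerate configuration.} Increasing a length by one amounts to subdividing an edge of the initial tree and hanging an independent tree from the new vertex. Run both dynamics with the same births and clocks at the common vertices. A mortal initial vertex $v$ dies at the first point of $R_v$ after its initial descendants have died. By induction from the leaves, no common vertex dies earlier in the larger tree. So, at every time, the first tree injects into the second without decreasing any distance, and $\Phi$ is at least as large on the second.

\emph{Step 3: rounding the lengths.} Fix $\theta$. The number $k$ of marks and the rescaled lengths of $\cC$ are tight, so we may restrict them to a bounded range. By Proposition \ref{prop:many}, and since $K$ is uniform, each $k$-configuration has probability at most $Cp^k/N=C\theta^kN^{-2k-1}$. In particular, the degenerate ones have total probability $O(1/N)$.

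For each shape, divide the range of the $2k+1$ rescaled lengths into cubes of side $\varepsilon$, which we call cells. Each cell has probability at most $C\varepsilon^{2k+1}$. By Step 2, the oscillations of $f_N$ over the cells on a line parallel to the main diagonal sum to at most $1$. There are $O(\varepsilon^{-2k})$ such lines. So the mean oscillation of $f_N$ over the cell containing $\cC$ is $O(\varepsilon)$.

Combining this with \eqref{eq:core}, for every $\zeta>0$ we can choose $\theta$ and finitely many cells so that, for large $N$, the variable $F_N$ is within $\zeta$ in $L^1$ of a combination of their indicators with coefficients in $[0,1]$. By Jensen's inequality, this remains true when the indicators are replaced by their conditional expectations given $X_0$.

\emph{Step 4: passage to the limit.} Along a subsequence, the rescaled process and $F_N$ converge jointly to a pair $(\cX,F)$. Along a further subsequence, the coefficients in Step 3 converge. The conditional probability of a cell given $X_0$ converges, jointly with the rest, to the corresponding probability for a Poisson sample from $\theta$ times the mass measure of $\cX_0$. This is because GHP convergence implies convergence of sampled distance matrices, and the boundaries of the cells are null for the Brownian tree. Thus $F$ is within $\zeta$ in $L^1$ of a function of $\cX_0$. As $\zeta$ is arbitrary, $F$ is a function of $\cX_0$.

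For any bounded continuous function $Z$ of finitely many states at non-positive times, the discrete Markov property gives $\EE[Z\Phi(\cX_t)]=\EE[ZF]$. By the monotone class theorem, the conditional law of $\cX_t$ given $(\cX_s,\,s\le0)$ depends only on $\cX_0$.

Since $r$ is a function of $\cX_0$, the same holds for $\cX^r$, for almost every $r\in[1,2]$ and all rational $t>0$. Path-continuity extends it to all $t>0$, and self-similarity to all $r$. By stationarity, this is the Markov property.
\end{proof}

The proof of Theorem \ref{thm:main} is complete.

\subsection{De-Poissonization}

\begin{proof}[Proof of Theorem \ref{thm:depois}]
Put $w_t=M_t^{-1/2}$ and $A_t=\int_0^tw_sds$. As $w$ is positive, continuous and stationary, $A$ is a homeomorphism of $\R$. The mass of $\cT_1$ has Laplace transform $e^{-\sqrt{2s}}$, so $w_0$ has density $\sqrt{2/\pi}\,e^{-\ell^2/2}$. After biasing, its density is $\ell e^{-\ell^2/2}$. Given $w_0=\ell$, the tree $w_0\odot\cX^1_0$ is $\cT_\ell$ conditioned to have mass $1$. This is the decomposition of the CRT along the path from its root to a sampled leaf \cite{AldousCRT,Pitman}.

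Let $\vartheta_t$ be the time shift. For a bounded continuous path functional $F$ and an integrable function $f$, stationarity of $\cX^1$ gives
\begin{align*}
 \int f(u)\,\EE\big[w_0\,F\circ\vartheta_{\rho(u)}\big]du&=\int\EE\big[w_0w_tf(A_t)\,F\circ\vartheta_t\big]dt\\
 &=\int\EE\big[w_{-t}w_0f(-A_{-t})F\big]dt=\EE[w_0F]\int f(u)du.
\end{align*}
By continuity in $u$, the time-changed process is stationary under the biased law. The construction commutes with time reversal, so the process is reversible. Its past and future at $u=0$ are functions of the past and future of $\cX^1$ at $t=0$, and the bias depends only on $\cX_0^1$. They are therefore conditionally independent given $\cX^1_0$. Finally, normalizing the mass loses no information, because $w_0$ is the trunk length of the normalized tree.
\end{proof}

\section{The time scale of the chain with $n$ vertices}\label{sec:fixed}

We run the leaf chain $(\mathsf T_t)$ in continuous time, with each non-root vertex selected at rate $1$, and we write $\Delta_t$ for the erosion depth at time $t$. The number of steps by time $t$ is Poisson with mean $(n-1)t$, and $\Delta$ is monotone. So the first assertion of Theorem \ref{thm:fixed} is equivalent to the statement that $\Delta_{t}/\sqrt n\to0$ in probability if and only if $t=t(n)=o(n^z)$.

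\subsection{Two tagged subtrees}

For $i<n$, a tree $S$ on $[n]\setminus\{i\}$ and $x\in S$, let $S^x$ be $S$ with the leaf $i$ attached to $x$. The Dirichlet form of $(\mathsf T_t)$ is
\begin{equation}\label{eq:En}
 \cE_n(F)=n^{2-n}\sum_{i,S}\ \min_{b\in\R}\sum_{x\in S}\big(F(S^x)-b\big)^2.
\end{equation}
Two vertices are \emph{incomparable} if neither lies in the subtree of the other. Let $\Omega$ be the event that $1$ and $2$ are incomparable, and let $A_1,A_2$ be the shapes of their subtrees. Choosing the label sets, the tree on the remaining $j$ labels, and the parents of $1$ and $2$, we find that $\Omega$ occurs with prescribed shapes with probability
\begin{equation}\label{eq:pair}
 \nu(A_1)\nu(A_2)\,w_n\big(n-|A_1|-|A_2|\big),\qquad w_n(j):=\frac{e^{n-j}(n-3)!\,j^{j+1}}{j!\,n^{n-2}}\one\{j\ge1\}.
\end{equation}
By Stirling's formula, $w_n(j)-\sqrt{j/n}\to0$ uniformly in $0\le j\le n$. In particular $w_n\le C$.

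The same count has two variants. First, the pairs $(i,S)$ with $i\notin\{1,2\}$ in which $1$ and $2$ are incomparable, with prescribed shapes, have total weight at most $C\nu(A_1)\nu(A_2)$ in \eqref{eq:En}. Second, for $k\ge2$, the vertices $1,\ldots,k$ are pairwise incomparable with prescribed shapes with probability at most $C_k\prod_i\nu(A_i)$.

\begin{proposition}\label{prop:frozen}
If $t=o(n^z)$, then $\Delta_t/\sqrt n\to0$ in probability.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ and let $h=\lceil\varepsilon\sqrt n\rceil$. By Lemma \ref{lem:erosion}, there is $s\asymp h^{1/a}$ with $u_s\ge\frac12$ on $\{\hgt\ge h\}$. Put $F=\one_\Omega\,u_s(A_1)u_s(A_2)$. In \eqref{eq:En}, take $b$ to be the value of the same expression on $S$ when $i\notin\{1,2\}$, and take $b=0$ otherwise. By \eqref{eq:spectral},
\[
 \cE_n(F)\le C\,\cE(u_s)\|u_s\|_2^2=C\,G(2s)g(2s)\le C_\varepsilon n^{-1-z}.
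\]

For large $n$ we have $u_s(\bullet)\le\frac18$, so $F':=(F-\frac18)_+$ vanishes whenever vertex $1$ is a leaf. Let $\sigma$ be the first time at which it is a leaf. The spectral theorem for the chain killed at $\sigma$, followed by the Cauchy--Schwarz inequality and reversibility, gives
\[
 \EE\big[F'(\mathsf T_0)^2\big]-t\,\cE_n(F')\le\EE\big[F'(\mathsf T_0)F'(\mathsf T_t);\sigma>t\big]\le\EE\big[F'(\mathsf T_0)^2;\sigma>t\big].
\]
Hence $\PP(F(\mathsf T_0)\ge\frac14,\,\sigma\le t)\le64\,t\,\cE_n(F)$. Let $Q$ be the number of ordered incomparable pairs in $\mathsf T_0$ whose subtrees both have height at least $h$ and whose first member is detached by time $t$. Since the labels are exchangeable, $\EE Q\le C_\varepsilon t\,n^{1-z}=o(n)$.

Suppose that $\mathsf T_0$ has two vertices with subtrees of height exactly $2h$, and that $\Delta_t\ge2h$. A vertex can be detached only after all its initial descendants have been. So at least $h$ detached vertices have initial subtrees with heights in $[h,2h)$. Each of them is incomparable with all vertices of at least one of the two subtrees of height $2h$. Thus $Q\ge h^2$, which has probability $o(1)$.

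Since the CRT is not a segment, the probability that two such vertices exist tends to $1$ when $n\to\infty$ and then $\varepsilon\to0$. The result follows.
\end{proof}

\subsection{The flux of a growth flow}

To show that the chain does move, we use a flow in which $A_1$ grows at the expense of $A_2$. For a single tree, the gradient of a function $\varphi$ is a flow whose total upward flux out of $T$ is $U\varphi(T)$. Conservation of the number of vertices forces us to control this flux in $L^2$. Norms and inner products in the next lemma refer to $\nu$.

\begin{lemma}\label{lem:flux}
There are $\Lambda>1$ and $c_0>0$ such that, for large $s$, the function $\varphi_s:=\int_1^\Lambda u_{sx}\,dx$ satisfies $-L\varphi_s\ge0$, $U\varphi_s\ge0$, and
\begin{gather*}
 \cE(\varphi_s)\le Cs^{-1-a},\qquad\|L\varphi_s\|_1\le Cs^{-1-a},\qquad\|L\varphi_s\|_2^2\le Cs^{-2-a},\\
 \|U\varphi_s\|_1\le Cs^{a-1},\qquad\|U\varphi_s\|_2^2\le Cs^{3a-2}.
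\end{gather*}
Moreover, the set $\mathcal A_s:=\{T\colon\hgt(T)\ge c_0s^a,\ |T|\le s^{2a}/c_0\}$ satisfies
\[
 \langle\one_{\mathcal A_s},-L\varphi_s\rangle\ge cs^{-1-a},\qquad\langle\one_{\mathcal A_s},U\varphi_s\rangle\ge cs^{a-1}.
\]
\end{lemma}

\begin{proof}
The backward equation gives $-L\varphi_s=(u_s-u_{\Lambda s})/s\ge0$, and $U\varphi_s\ge0$ by monotonicity. The first three bounds follow from \eqref{eq:spectral}. By Lemma \ref{lem:erosion}, there is $C_1$ with $u_s\ge\frac12$ on $\{\hgt\ge C_1s^a\}$, and this set has measure at least $1/(C_1s^a)$. Choose $\Lambda$ so that $g(\Lambda s)\le1/(4C_1s^a)$ for large $s$. Then the integral of $-L\varphi_s$ over this set is at least $cs^{-1-a}$.

\emph{First moment of the flux.} Let $V^k_t(T)$ be the sum of $\nabla_xu_t(T)$ over the vertices $x$ in generations $0,\ldots,k-1$. Thus $V^0_t=0$ and $V_t^k\uparrow Uu_t$. By \eqref{eq:recursion}, with $v,v'$ ranging over the children of the root,
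\begin{equation}\label{eq:V}
 V^{k+1}_t(T)=\int_0^tG(t-y)e^{g(y)}\Big[G(y)\prod_v\big(1-u_y(T_v)\big)+\sum_vV^k_y(T_v)\prod_{v'\ne v}\big(1-u_y(T_{v'})\big)\Big]dy.
\end{equation}
Under $\nu$, the $T_v$ form a Poisson process, and the first product has mean $e^{-g(y)}$. The Mecke formula gives $\nu(V^{k+1}_\cdot)=G*(G+\nu(V_\cdot^k))$, that is,
\begin{equation}\label{eq:first}
 \nu(V_t^k)=\sum_{i=2}^{k+1}G^{*i}(t).
\end{equation}
Let $q=\sum_{i\ge1}G^{*i}$ be the renewal density of the probability density $G$. By \eqref{eq:tails} and \cite[Section XIV.3]{Feller}, $\int_0^tq\sim ct^a$. As $G$ is completely monotone, it has decreasing failure rate, so $q$ is non-increasing \cite{Brown}. Since $q(0)=1$, we obtain
\[
 q(t)\le C(1+t)^{a-1},\qquad q*q(t)\le C(1+t)^{2a-1}.
\]
Also $\|U\varphi_s\|_1=s^{-1}\int_s^{\Lambda s}(q-G)\asymp s^{a-1}$. By \eqref{eq:first}, the trees of height less than $k$ contribute at most $k/s$ to this norm.

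\emph{Second moment.} Multiply \eqref{eq:V} at two times $t,t'$ and apply the Mecke formula again. By \eqref{eq:spectral}, the product $\prod_v(1-u_y(T_v))(1-u_{y'}(T_v))$ has mean $e^{-g(y)-g(y')+g(y+y')}$. The terms in which both sums select the same child give $\langle V^k_y,V^k_{y'}\rangle$ times this mean. All other terms together give at most $q(y)q(y')$ times this mean. Hence
\[
 \langle V_t^{k+1},V_{t'}^{k+1}\rangle\le\int_0^t\!\!\int_0^{t'}G(t-y)G(t'-y')e^{g(y+y')}\big[\langle V_y^k,V_{y'}^k\rangle+q(y)q(y')\big]dy'dy.
\]
For $Z_k(\ell):=\int_0^\ell\langle V_t^k,V^k_{\ell-t}\rangle dt$, this yields
\[
 Z_{k+1}\le G*G*(e^gZ_k)+e\,q*q.
\]
The renewal equation gives $G*G*e^g=G*(1-G)\le1-g$. Suppose that $Z_k(\ell)\le C_2(1+\ell)^{3a-1}$ for all $\ell$. This bound is increasing in $\ell$ because $a>\frac13$. Therefore
\[
 Z_{k+1}(\ell)\le C_2(1+\ell)^{3a-1}\big(1-g(\ell)\big)+C(1+\ell)^{2a-1}\le C_2(1+\ell)^{3a-1},
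\]
provided $C_2$ is large. As $Z_0=0$, the bound holds for every $k$. By monotone convergence,
\[
 \|U\varphi_s\|_2^2\le s^{-2}\sup_k\int_0^{2\Lambda s}Z_k(\ell)d\ell\le Cs^{3a-2}.
\]

Finally, \eqref{eq:GW} and the Cauchy--Schwarz inequality show that the trees with $|T|>s^{2a}/c_0$ contribute at most $Cc_0^{1/4}s^{-1-a}$ to $\|L\varphi_s\|_1$ and at most $Cc_0^{1/4}s^{a-1}$ to $\|U\varphi_s\|_1$. The two lower bounds follow on taking $c_0$ small.
\end{proof}

\subsection{Motion at time $n^z$}

\begin{proposition}\label{prop:moves}
Let $\delta>0$ and $t=\delta n^z$. There is no subsequence along which $\Delta_t/\sqrt n\to0$ in probability.
\end{proposition}

\begin{proof}
Let $s_1<s_2$ be fixed multiples of $n^z$, to be chosen below, and abbreviate $\phi_j=\varphi_{s_j}$. For $i\notin\{1,2\}$, and for $S$ in which $1$ and $2$ are incomparable with subtrees $A_1,A_2$, define
\[
 \theta(i,S,x):=\begin{cases}\nabla_x\phi_1(A_1)\,U\phi_2(A_2)&\text{if }x\in A_1,\\-U\phi_1(A_1)\,\nabla_x\phi_2(A_2)&\text{if }x\in A_2.\end{cases}
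\]
Set $\theta=0$ in all other cases. By construction, $\sum_x\theta(i,S,x)=0$. Let $\xi(T)$ be the sum of $\theta(i,S,x)$ over the triples with $S^x=T$, and let $\|\theta\|^2:=n^{2-n}\sum\theta^2$. By \eqref{eq:En} and the Cauchy--Schwarz inequality, every function $F$ satisfies
\begin{equation}\label{eq:flow}
 \EE[F\xi]=n^{2-n}\sum_{i,S,x}\theta(i,S,x)F(S^x)\le\|\theta\|\,\cE_n(F)^{1/2}.
\end{equation}

Put $\psi_j:=-L\phi_j-e\phi_j(\bullet)\one_{\{\bullet\}}$. By the formula for $L$, the sum of $\phi_j(A)-\phi_j(A-v)$ over the non-root leaves $v$ of $A$ is $e^{-1}(U\phi_j+\psi_j)(A)$. The products of the two fluxes cancel in $\xi$, leaving
\[
 e\,\xi=\one_\Omega\big[\psi_1(A_1)\,U\phi_2(A_2)-U\phi_1(A_1)\,\psi_2(A_2)\big].
\]
We have $\phi_j(\bullet)\le Cs_j^{-1-a}$ and $s_j^{2a}\asymp n$. So Lemma \ref{lem:flux} and \eqref{eq:pair} give
\begin{equation}\label{eq:norms}
 \EE\xi^2\le Cn^{1-4z},\qquad\|\theta\|^2\le Cn^{1-3z}.
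\end{equation}

Let $h_j=\lceil c_0s_j^a\rceil$, and let $\chi$ be the indicator that $\Omega$ occurs and $\hgt(A_j)\ge h_j$ for $j=1,2$. Choose $s_2$ so that $s_2^{2a}/c_0=n/4$. Then, for large $n$, the factor $w_n$ in \eqref{eq:pair} is at least $\frac12$ on $\mathcal A_{s_1}\times\mathcal A_{s_2}$. By Lemma \ref{lem:flux},
\[
 \EE[\chi\xi]\ge\frac1{s_1s_2}\Big(c\,(s_2/s_1)^a-C\,(s_1/s_2)^a\Big),
\]
with constants that do not depend on $s_1/s_2$. We fix this ratio small enough that $\EE[\chi\xi]\ge cn^{-2z}$.

Let $(P_t)$ be the semigroup of the chain, and put
\[
 p:=\EE\big[\chi\,(\chi-P_t\chi)\big]=\PP\big(\chi(\mathsf T_0)=1,\ \chi(\mathsf T_t)=0\big).
\]
By the spectral theorem, $\EE(\chi-P_t\chi)^2\le p$ and $\cE_n(P_t\chi)\le p/t$. Applying \eqref{eq:flow} to $P_t\chi$ and using \eqref{eq:norms},
\[
 cn^{-2z}\le\EE\big[(\chi-P_t\chi)\xi\big]+\EE\big[(P_t\chi)\,\xi\big]\le C\sqrt p\;n^{1/2-2z}.
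\]
Thus $p\ge c/n$. Let $Q$ be the number of ordered pairs of vertices that satisfy the condition defining $\chi$ at time $0$ but not at time $t$. By exchangeability, $\EE Q\ge cn$.

We now bound $Q$ in terms of $\Delta_t$. Suppose that both members of an incomparable pair have initial subtrees whose heights exceed the respective thresholds by more than $\Delta_t$. Then they and their ancestors stay in place, as do paths of lengths $h_1$ and $h_2$ in their subtrees. Such a pair is not counted by $Q$. Let $Z$ be the number of vertices of $\mathsf T_0$ whose subtree has height exactly $h_1$. For each $h\ge h_1$, at most $Z$ vertices have a subtree of height exactly $h$. Therefore
\[
 Q\le2Z^2(\Delta_t+1)\big(\hgt(\mathsf T_0)+1\big).
\]
The vertices counted by $Z$ are pairwise incomparable. So, for $k\ge2$, the $k$th factorial moment of $Z$ is at most $C_kn^k\nu(\hgt=h_1)^k$, which is bounded by \eqref{eq:GW}. Also $\Delta_t\le\hgt(\mathsf T_0)$, and $\hgt(\mathsf T_0)/\sqrt n$ has bounded moments. If $\Delta_t/\sqrt n\to0$ in probability along a subsequence, then $\EE Q=o(n)$ along it, a contradiction.
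\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
The equivalence follows from Propositions \ref{prop:frozen} and \ref{prop:moves}, since $\Delta_t$ is monotone in $t$.

For the relaxation time, let $F=\min(\hgt/\sqrt n,1)$. Its variance is bounded below, by convergence to the CRT. We have $\hgt(\mathsf T_t)\ge\hgt(\mathsf T_0)-\Delta_t-1$. By Proposition \ref{prop:frozen} and reversibility, $F(\mathsf T_t)-F(\mathsf T_0)\to0$ in probability whenever $t=o(n^z)$. If the relaxation time in continuous time were $o(n^z)$ along a subsequence, we could choose such a $t$ for which the covariance of $F(\mathsf T_0)$ and $F(\mathsf T_t)$ tends to zero, which is impossible. The relaxation time in discrete steps is larger by the factor $n-1$.
\end{proof}

\appendix

\section{Power-law decay in the renewal equation}\label{app}

We use only the following consequences of Lemma \ref{lem:renewal}. The function $g$ is positive, convex and $C^1$, it decreases from $1$ to $0$, and $G=-g'$ satisfies $G+G*e^g=1$.

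\begin{proposition}\label{prop:power}
There is $\kappa\in(0,\infty)$ such that $g(t)\sim\kappa t^{-a}$ and $G(t)\sim a\kappa t^{-1-a}$.
\end{proposition}

The proof uses the symmetric bilinear form
\[
 B(f,h)(t):=\iint_{x,y<t<x+y}f'(x)h'(y)\,dx\,dy=\int_0^t\big(f(x)-f(t)\big)\big(-h'(t-x)\big)dx,
\]
which also appears in \cite{PR}. The second expression and symmetry give a comparison principle. If $f\le\tilde f$ and $h\le\tilde h$ on $(0,t]$, with equality at $t$, and all four functions are non-increasing, then $B(f,h)(t)\le B(\tilde f,\tilde h)(t)$.

For $b,b'\in(0,1)$, the powers $t^{-b}$ and $t^{-b'}$ have $B=\Theta(b,b')t^{-b-b'}$, where
\[
 \Theta(b,b')=\int_0^1(x^{-b}-1)\,b'(1-x)^{-1-b'}dx.
\]
This is symmetric and strictly increasing in each argument. A beta integral gives $\Theta(b,b)=1-\Gamma(1-b)^2/\Gamma(1-2b)$, which increases from $0$ to $1$ on $(0,\frac12)$. So \eqref{eq:a} has a unique root, characterized by $\Theta(a,a)=\frac12$. Since $\Theta(\frac13,\frac13)=0.31\ldots$, we have $a>\frac13$. For the truncated powers $p_b(t):=\min(1,t^{-b})$, removing the regions $x<1$ and $y<1$ from the double integral gives
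\begin{equation}\label{eq:trunc}
 B(p_b,p_{b'})(t)=\Theta(b,b')t^{-b-b'}+O\big(t^{-1-b}+t^{-1-b'}\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:power}]
Subtracting $e^{g(t)}\int_0^tG$ from both sides of the renewal equation gives
\[
 G+B(e^g,g)=1-(1-g)e^g.
\]
The right side lies between $\frac12g^2$ and $\frac12g^2+g^3$, and $1\le e^g\le1+2g$. Therefore
\begin{equation}\label{eq:two}
 \tfrac12g^2-G-B(g^2,g)\ \le\ B(g,g)\ \le\ \tfrac12g^2+g^3.
\end{equation}

\emph{Step 1: upper bound.} Let $P$ be one of the positive non-increasing functions specified below, and suppose that $g/P$ is unbounded. Then there are arbitrarily large $t$ at which $g/P$ attains its maximum over $[0,t]$, with value $\alpha\ge1$. At such a point, $G\le\alpha|P'|$. The comparison principle and the left inequality in \eqref{eq:two} give, at $t$,
\begin{equation}\label{eq:touch}
 \tfrac12P^2-B(P,P)\le|P'|+\frac gP\,B(P^2,P).
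\end{equation}

First take $P=p_{3a/4}$. By \eqref{eq:trunc}, the left side is asymptotic to a positive multiple of $P^2$. The right side is $o(P^2)$, since $g\to0$. This contradiction shows that $g=O(t^{-3a/4})$.

Next let $b=3a/2$ and $P=p_a-\frac12p_b$. Since $\Theta(a,a)=\frac12$ and $a<b<1$, the left side of \eqref{eq:touch} is
\[
 \big(\Theta(a,b)-\tfrac12+o(1)\big)t^{-a-b},
\]
with a positive leading coefficient. We have $|(P^2)'|\le C|p_{2a}'|$ and $|P'|\le|p_a'|$, so $B(P^2,P)=O(t^{-3a})$. The right side is therefore $O(t^{-1-a}+g(t)t^{-2a})=o(t^{-a-b})$. This is again a contradiction, so $g=O(t^{-a})$.

\emph{Step 2: lower bound.} Let $P=p_a+\frac12p_b$, and suppose that $\inf g/P=0$. There are arbitrarily large $t$ at which $g/P$ attains its minimum over $[0,t]$, with value at most $1$. At such points, comparison and the right inequality in \eqref{eq:two} give $B(P,P)-\frac12P^2\le P^3$. The left side is $(\Theta(a,b)-\frac12+o(1))t^{-a-b}$, while the right side is $O(t^{-3a})$. As $b<2a$, this is impossible.

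Hence $g(t)\asymp(1+t)^{-a}$. By convexity,
\[
 \frac{g(t)-g(\Lambda t)}{(\Lambda-1)t}\le G(t)\le\frac{2g(t/2)}t,
\]
and a large fixed $\Lambda$ gives $G(t)\asymp(1+t)^{-1-a}$. Now \eqref{eq:two} yields $B(g,g)=\frac12g^2+O(t^{-3a})$.

\emph{Step 3: a linear equation.} Put $w(t)=t^ag(t)$ and $p(t)=t^{-a}$. The functions $w(t)$ and $tw'(t)$ are bounded, so
\begin{equation}\label{eq:lip}
 |w(tx)-w(t)|\le C(1-x)\qquad\text{for }0<x<1.
\end{equation}
For fixed $t\ge1$, bilinearity and $\Theta(a,a)=\frac12$ give
\[
 B\big(g-w(t)p,\ g+w(t)p\big)(t)=B(g,g)(t)-\tfrac12g(t)^2=O(t^{-3a}).
\]
The first argument vanishes at $t$. Multiplying by $t^{2a}$, we obtain
\begin{equation}\label{eq:linear}
 \int_0^1\big(w(tx)-w(t)\big)k_t(x)\,dx=O(t^{-a}),
\end{equation}
where, uniformly in $t\ge1$,
\[
 k_t(x):=x^{-a}\big[t^{1+a}G(t(1-x))+a\,w(t)(1-x)^{-1-a}\big]\asymp x^{-a}(1-x)^{-1-a}.
\]

\emph{Step 4: convergence.} Let $\kappa=\limsup_{t\to\infty}w(t)\in(0,\infty)$, and choose $s_n\to\infty$ with $w(s_n)\to\kappa$. At $t=s_n$, the positive part of the integrand in \eqref{eq:linear} has integral tending to zero, by \eqref{eq:lip} and dominated convergence. By \eqref{eq:linear}, so does the negative part. Equicontinuity then shows that $w(s_nx)\to\kappa$ locally uniformly in $x\in(0,1]$.

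Fix a large $\Lambda$, put $\varepsilon=\Lambda^{-1/2}$, and consider $v(t):=w(t)-\varepsilon(s_n/t)^a$. For large $n$ we have $v>\kappa-2\varepsilon\Lambda^a$ on $[s_n/\Lambda,s_n]$. Suppose that there is a first $t>s_n$ at which $v$ reaches this level, and write $y=s_n/t$. Then
\[
 w(tx)-w(t)\ge\varepsilon y^a(x^{-a}-1)\qquad\text{for }y/\Lambda\le x\le1.
\]
So the left side of \eqref{eq:linear} is at least
\[
 c\varepsilon y^a-C(y/\Lambda)^{1-a}\ge y^a\big(c\Lambda^{-1/2}-C\Lambda^{a-1}\big),
\]
and the last bracket is positive for large $\Lambda$, because $a<\frac12$. The right side of \eqref{eq:linear} is $O(y^as_n^{-a})$. For large $n$ this is a contradiction.

It follows that $\liminf_{t\to\infty}w(t)\ge\kappa-2\Lambda^{a-1/2}$. Letting $\Lambda\to\infty$ gives $w(t)\to\kappa$. The asymptotics of $G$ follow from the monotone density theorem.
\end{proof}

\end{document}
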